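\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,url}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qnr}{\Q_p^{\text{\rm nr}}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\Pri}{{\mathcal P}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\hh}{\hat{h}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}%
                      {\hspace*{\fill}\nobreak$\Box$\par\medskip}
\newenvironment{ProofOf}[1]{\par\noindent{\sc Proof of #1:}}%
                       {\hspace*{\fill}\nobreak$\Box$\par\medskip}

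\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}

\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Genus one models without small points]%
{A positive proportion of genus one models are soluble but have no
small points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, for every $T$, a positive proportion of all elliptic curves
over $\Q$ have rank one and a generator whose canonical height is at least
$T$ times the logarithmic height of the curve. We deduce that a positive
proportion of genus one models of degree $2$, $3$, $4$ or $5$ have rational
points, but none of height bounded by the $T$th power of their largest
coefficient. In particular there is no polynomial search bound for
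rational points on plane cubics.
\end{abstract}

\maketitle

\section*{Introduction}

Let $E$ be an elliptic curve over $\Q$, of naive height $H(E)$. To look for
generators of $E(\Q)$ by $n$-descent, one writes down equations for the
$n$-coverings of $E$, makes their coefficients small, and searches for
rational solutions. The second step is carried out in \cite{CFS} for
$n=2,3,4$ and in \cite{F} for $n=5$.

It remains to ask how far the search must then go. A soluble conic has a
point whose height is bounded by a fixed power of the coefficients
\cite{Ca}. In the language of \cite{M} this is a {\em polynomial search
bound}. In genus one no such bound is expected, since the conjecture of
Birch and Swinnerton-Dyer suggests that the canonical height of a generator
is often a power of $H(E)$; see \cite{La}. But that conjecture only
determines the product of the regulator and the order of the
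Tate-Shafarevich group. The lower bounds for canonical heights proved in
\cite{HS} for curves of bounded Szpiro ratio, and in \cite{LB}, \cite{LT}
for almost all curves, are of the form $c \log H(E)$ for particular
constants $c$. Real quadratic fields with regulator much larger than the
logarithm of the discriminant were constructed by Yamamoto \cite{Y}. We
know of no published analogue for elliptic curves over $\Q$, even along a
sparse sequence.

We show that for every $T$ a positive proportion of all elliptic curves
have rank one and a generator of canonical height at least $T \log H(E)$.
Using minimisation and reduction we deduce that every polynomial search
bound fails for a positive proportion of plane cubics, and likewise for
genus one models of degrees $2$, $4$ and $5$. We also obtain generators of
height $\gg (\log H(E))^2/\log\log H(E)$. This is still far from the
conjectured size, and the proportions we obtain tend to $0$ as $T$ grows.

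The idea is to add together points on $2^k$ quadratic twists of $E$. These
points are orthogonal, so the sum has about $2^k$ times their height. A
pigeonhole argument chooses the twists so that the sum is divisible by
$2^k$ over a multiquadratic field. The quotient is then about $2^k$ times
smaller than the points we started with, and yet it satisfies a lower bound
that is independent of $k$. The divisibility comes from a form of the
relation between cocycles on a cube of twists that Smith
\cite[Section~2]{Sm} introduced to study $2^\infty$-Selmer groups. Our
supply of curves of rank one comes from \cite{BS5}, \cite{BSZ}, \cite{Z},
and we pass from curves to models by the method Bhargava \cite{B} used to
show that a positive proportion of plane cubics are soluble.

\section{Heights and twists}
\label{sec:ht}

An elliptic curve $E/\Q$ has a unique equation $y^2 = x^3 + Ax + B$ with
$A,B \in \Z$ such that no prime $p$ satisfies both $p^4 \mid A$ and
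$p^6 \mid B$. Its {\em height} is $H(E) = \max(4|A|^3,27B^2)$. The number
of curves with $H(E) \le X$ is asymptotic to a constant times $X^{5/6}$,
and all densities refer to this ordering. We write $\Delta_E$ for the
minimal discriminant. The canonical height on $E(\Qbar)$ is
$\hh(P) = \frac12 \lim_{r \to \infty} 4^{-r} h(x(2^r P))$, where $h$ is the
absolute logarithmic height. We put
\[ R(E) = \inf \{ \hh(P) : P \in E(\Q) \text{ of infinite order} \}. \]
So $R(E) = \infty$ if $E$ has rank zero, and $R(E)$ is the height of a
generator if $E$ has rank one.

Let $\Gamma = \Gal(\Qbar/\Q)$. For a squarefree integer $d$ we write
$\chi_d(\sigma) = \sigma(\sqrt{d})/\sqrt{d}$, and $E^d$ for the twist
$y^2 = x^3 + Ad^2 x + Bd^3$. We identify $E^d[2]$ with $E[2]$, and
\[ E^d(\Q) = \{ P \in E(\Qbar) : \sigma P = \chi_d(\sigma) P
   \text{ for all } \sigma \in \Gamma \}. \]
The second identification preserves $\hh$.

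\begin{Definition}
(i) A prime $p>3$ is {\em silent} for $E$ if $x^3+Ax+B$ is irreducible mod
$p$. A positive squarefree integer is silent if all its prime factors are. \\
(ii) The curve $E$ is {\em admissible} if $j(E)$ is integral at $2$ and, for
each odd prime $p$ of bad reduction, either $v_p(\Delta_E)=1$, or the
Kodaira symbol is ${\rm I}_0^*$ and $E(\Q_p)[2]=0$. \\
(iii) We write $Z(E)$ for the group of continuous cocycles
$\Gamma \to E[2]$ whose class is unramified at every odd prime. It is
unchanged when $E$ is replaced by a quadratic twist.
\end{Definition}

If $p$ is odd then $H^1(\Q_p,E[2])$ has order $(\# E(\Q_p)[2])^2$. If
moreover $v_p(\Delta_E) \le 1$ then the special fibre of the N\'eron model
is a semi-abelian variety, and so $E(\Qnr)$ is $2$-divisible. Hence for an
admissible curve every odd prime $p$ satisfies at least one of the
conditions
\begin{equation}
\label{dich}
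 \text{(a) } \, H^1(\Q_p,E[2]) = 0, \qquad
 \text{(b) } \, E(\Qnr) = 2E(\Qnr).
\end{equation}
Silent primes are primes of good reduction, and they satisfy (a). Part
(ii) of the next lemma is a standard use of them; compare \cite{MR}.

\begin{Lemma}
\label{lem:sel}
Let $E$ be admissible.
\begin{enumerate}
\item We have $\# Z(E) \le 64 \, \# \Sel_2(E)$.
\item If $d \equiv 1 \pmod 8$ is silent then $\Sel_2(E^d) = \Sel_2(E)$.
\end{enumerate}
\end{Lemma}

\begin{Proof}
Let $p$ be odd. By~(\ref{dich}) the image of $E(\Q_p)/2E(\Q_p)$ in
$H^1(\Q_p,E[2])$ is contained in the unramified subgroup. Both groups have
order $\# E(\Q_p)[2]$, so they are equal.

(i) The local Selmer conditions at $2$ and $\infty$ have index at most $8$
and $2$ respectively, and there are at most $4$ coboundaries.

(ii) The curve $E^d$ is also admissible, so the local conditions agree at
odd primes. They agree at $2$ and $\infty$ because $d$ is a square in
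$\Q_2$ and in $\R$.
\end{Proof}

Let $\Delta'_E$ be the odd part of $|\Delta_E|$, and put
\[ \la(E) = \tfrac{1}{12} \log \Delta'_E
   - \tfrac{1}{24} \log \max(1,|j(E)|) - c_0, \]
where $c_0$ is an absolute constant, chosen large enough for the next lemma
to hold. The proof is the usual one by local heights, as in \cite{HS}. What
matters to us is that the degree of $L$ does not appear.

\begin{Lemma}
\label{lem:lower}
Let $E$ be admissible, and let $L$ be a number field unramified at the odd
primes dividing $\Delta_E$. If $Q \in E(L)$ has infinite order then
$\hh(2Q) \ge \la(E)$.
\end{Lemma}

\begin{Proof}
Put $P = 2Q$. By \cite[Chapter VI]{Si} we have
\[ \hh(P) = \sum_v \frac{[L_v:\Q_v]}{[L:\Q]} \, \la_v(P), \]
where the local heights $\la_v$ do not depend on the Weierstrass equation
and are unchanged by extending the field. If $v$ is finite, and $P$ has
non-singular reduction on a $v$-integral equation of discriminant $\Delta$,
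then $\la_v(P) \ge -\frac1{12} \log |\Delta|_v$ by
\cite[Theorem VI.4.1]{Si}. So $\la_v(P) \ge 0$ at all places of potentially
good reduction, including those above $2$.

Suppose $v$ lies above an odd prime $p \mid \Delta_E$. Since $L_v/\Q_p$ is
unramified, a minimal equation stays minimal and the Kodaira symbol is
still ${\rm I}_1$ or ${\rm I}_0^*$. The component group is killed by $2$,
so $P$ has non-singular reduction and
$\la_v(P) \ge \frac1{12} v_p(\Delta_E) \log p$.

Finally let $v$ be infinite. We write $E(\C) = \C^\times/q^\Z$ with
$|q| \le e^{-\pi\sqrt3}$, and represent $\pm P$ by $u$ with $|u| = |q|^t$
and $0 \le t \le \frac12$. By \cite[Theorem VI.3.4]{Si},
\[ \la_v(P) = -\tfrac12 (t^2 - t + \tfrac16) \log|q| - \log|1-u|
   - \sum_{r \ge 1} \log |(1-q^r u)(1-q^r u^{-1})|. \]
This is at least $\frac1{24} \log|q| - O(1)$. Since $j(E) - q^{-1}$ is
bounded, it is at least $-\frac1{24} \log\max(1,|j(E)|) - O(1)$. Summing
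over $v$ proves the lemma.
\end{Proof}

\section{Large generator theorems}
\label{sec:thms}

\begin{Theorem}
\label{thm:main}
There is an absolute constant $C$ such that, for every $T \ge 2$, the
elliptic curves $E/\Q$ of rank one with
\[ R(E) \ge T \log H(E) \]
have lower density at least $\exp(-C \, T \log T)$ among all elliptic
curves.
\end{Theorem}

A {\em genus one model} $\Phi$ of degree $n = 2,3,4,5$ is respectively a
binary quartic, a ternary cubic, a pair of quadratic forms in $4$
variables, or an alternating $5 \times 5$ matrix of linear forms in $5$
variables. It defines a curve $\CC_\Phi$, which is $z^2 = \Phi(x,y)$ if
$n=2$ and is cut out by the $4 \times 4$ Pfaffians if $n=5$. We call $\Phi$
{\em non-singular} if $\CC_\Phi$ is a smooth curve of genus one. We write
$\|\Phi\|$ for the largest absolute value of a coefficient. For
$Q \in \CC_\Phi(\Q)$ we write $H(Q)$ for the multiplicative height of its
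image in $\PP^{n-1}$.

\begin{Theorem}
\label{thm:models}
Let $n \in \{2,3,4,5\}$ and $T \ge 1$. When the genus one models of degree
$n$ with integer coefficients are ordered by $\|\Phi\|$, a set of positive
lower density are non-singular and satisfy
\[ \CC_\Phi(\Q) \not= \emptyset \qquad \text{ and } \qquad
   H(Q) > \|\Phi\|^T \, \text{ for all } Q \in \CC_\Phi(\Q). \]
\end{Theorem}

In Theorem~\ref{thm:main} we may also let $T$ grow with the height. For
this we use the case $p=2$ of the converse theorem in the recent preprint
\cite{O}: an elliptic curve over $\Q$ whose $p^\infty$-Selmer group has
$\Z_p$-corank one has rank one. That preprint is used nowhere else in the
paper.

\begin{Theorem}
\label{thm:unif}
There are absolute constants $c,C>0$ such that, if $X$ is sufficiently
large and $2 \le T \le c \log X/\log\log X$, then at least
$X^{5/6} \exp(-C \, T \log T)$ elliptic curves of height at most $X$ have
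rank one and $R(E) \ge T \log X$.
\end{Theorem}

In particular at least $X^{5/6-\eps}$ curves of height at most $X$ have
rank one and $R(E) \gg_\eps (\log X)^2/\log\log X$.

In Sections~\ref{sec:box} and~\ref{sec:exc} we construct a finite set of
twists, independent of $E$, of which only a small proportion can have a
small point. Theorems~\ref{thm:main} and~\ref{thm:unif} are deduced in
Section~\ref{sec:rank}, and Theorem~\ref{thm:models} in
Section~\ref{sec:models}. In Section~\ref{sec:ex} we give an example with
generators of the size in the last paragraph that does not depend on
\cite{O}.

\section{Boxes of twists}
\label{sec:box}

Throughout this section $E$ is admissible. We fix
$\gamma_1, \ldots, \gamma_t \in \Gamma$ such that no non-zero element of
$Z(E)$ vanishes at all of them. If $\# Z(E) \le 2^t$ then this is possible,
since the $\gamma_i$ may be chosen in turn to lower the dimension of the
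subspace on which they all vanish, until it is zero.

Let $k \ge 1$. For $P \in E^d(\Q)$ we choose $S \in E(\Qbar)$ with
$2^k S = P$, and put
\[ \phi(\sigma) = \sigma S - \chi_d(\sigma) S \in E[2^k]. \]
Directly from the definition,
\begin{equation}
\label{cocycle}
 \phi(\sigma \tau) = \sigma \phi(\tau) + \chi_d(\tau) \phi(\sigma).
\end{equation}
The {\em colour} of $(d,S)$ is
$(\phi(\gamma_1), \ldots, \phi(\gamma_t)) \in E[2^k]^t$.

A {\em box} is a family of integers $d_x = \prod_{i=1}^k p_{i,x_i}$,
indexed by $x \in \{0,1\}^k$, where the $2k$ primes $p_{i,0}, p_{i,1}$ are
distinct.

\begin{Theorem}
\label{thm:box}
Let $(d_x)$ be a box of silent integers, and $L$ the field generated by the
$\sqrt{d_x}$. Let $P_x = 2^k S_x \in E^{d_x}(\Q)$, and suppose that the
pairs $(d_x,S_x)$ all have the same colour.
\begin{enumerate}
\item The point $Q = \sum_x S_x$ belongs to $E(L)$.
\item If the $P_x$ have infinite order then
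$\max_x \hh(P_x) \ge 2^{k-2} \la(E)$.
\end{enumerate}
\end{Theorem}

We write $\chi_x$ and $\phi_x$ for the functions attached to $(d_x,S_x)$. A
{\em face} of dimension $j$ is a subset $F \subset \{0,1\}^k$ obtained by
fixing $k-j$ of the co-ordinates. For such a face we put
\[ f_F = 2^{k-j} \sum_{x \in F} \phi_x. \]
The theorem will follow from the next lemma.

\begin{Lemma}
\label{lem:face}
Under the hypotheses of Theorem~\ref{thm:box} we have $f_F = 0$ for every
face $F$.
\end{Lemma}

\begin{Proof}
We use induction on $j = \dim F$. If $j=0$ then $f_F = 2^k \phi_x = 0$. So
let $j \ge 1$. Splitting $F$ into two faces $F'$ and $F''$ of dimension
$j-1$ gives $2 f_F = f_{F'} + f_{F''} = 0$. Therefore $f_F$ takes values in
$E[2]$.

We next show that $f_F$ is a cocycle. Let $I$ be the set of co-ordinates
that vary on $F$, and let $o \in F$ be the vertex with $o_i = 0$ for all
$i \in I$. For $J \subset I$ let $F_J$ be the face of $F$ on which $x_i=1$
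for all $i \in J$. It has dimension $j - |J|$. Given $\tau \in \Gamma$, let
$I_\tau$ be the set of $i \in I$ for which $\tau$ changes the sign of
$\sqrt{p_{i,0} p_{i,1}}$. Then for $x \in F$ we have
\[ \chi_x(\tau) = \chi_o(\tau) \prod_{i \in I_\tau} (1 - 2x_i)
  = \chi_o(\tau) \sum_{J \subset I_\tau} (-2)^{|J|} \prod_{i \in J} x_i. \]
Summing~(\ref{cocycle}) over $F$ and multiplying by $2^{k-j}$, we obtain
\[ f_F(\sigma\tau) = \sigma f_F(\tau)
   + \chi_o(\tau) \sum_{J \subset I_\tau} (-1)^{|J|} f_{F_J}(\sigma). \]
The terms with $J \not= \emptyset$ vanish by the induction hypothesis.
Since $2 f_F = 0$ we are left with
$f_F(\sigma\tau) = \sigma f_F(\tau) + f_F(\sigma)$, as required.

Now let $p$ be an odd prime. We claim that the class of $f_F$ is unramified
at $p$. This is clear if $p$ satisfies~(\ref{dich})(a), and so in
particular if $p$ divides one of the $d_x$. Otherwise $p$
satisfies~(\ref{dich})(b), and all the $\chi_x$ are unramified at $p$. We
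fix an embedding $\Qbar \subset \Qbar_p$ and put
$W = 2^{k-j} \sum_{x \in F} S_x$. For $\sigma$ in the inertia group we have
$f_F(\sigma) = \sigma W - W$. Since $2f_F = 0$ it follows that
$2W \in E(\Qnr)$, and hence that $2W = 2W'$ for some $W' \in E(\Qnr)$. So
on the inertia group $f_F$ is the coboundary of $W - W' \in E[2]$. This
proves the claim.

We have shown that $f_F \in Z(E)$. Since the colours are equal,
\[ f_F(\gamma_i) = 2^{k-j} \cdot 2^j \, \phi_o(\gamma_i) = 0 \]
for $i = 1, \ldots, t$. By the choice of the $\gamma_i$ it follows that
$f_F=0$.
\end{Proof}

\begin{ProofOf}{Theorem~\ref{thm:box}}
(i) Taking $F = \{0,1\}^k$ in Lemma~\ref{lem:face} gives
$\sigma Q = \sum_x \chi_x(\sigma) S_x$ for all $\sigma \in \Gamma$. So $Q$
is fixed by $\Gal(\Qbar/L)$. \\
(ii) The height pairing is $\Gamma$-invariant and the characters $\chi_x$
are distinct. Therefore the $P_x$ are pairwise orthogonal, and
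\[ 4^{k-1} \hh(2Q) = \hh\Big(\sum_x P_x\Big) = \sum_x \hh(P_x). \]
In particular $Q$ has infinite order. The only odd primes ramified in $L$
are silent, and so are primes of good reduction. By Lemma~\ref{lem:lower}
the sum on the right is at least $4^{k-1}\la(E)$. It has $2^k$ terms.
\end{ProofOf}

\section{The number of exceptional twists}
\label{sec:exc}

Let $\Pri$ be a set of primes $p \equiv 1 \pmod 8$ of positive natural
density, and let $k \ge 2$. We list $\Pri$ in increasing order and cut off
consecutive blocks $Y_1, \ldots, Y_k$ with
\[ \# Y_i = 2^{12 k \cdot 2^i}. \]
Let $\DD = \{ p_1 \cdots p_k : p_i \in Y_i \}$, and let $D$ be its largest
element. The $r$th element of $\Pri$ is $O(r^2)$, so
\begin{equation}
\label{sizeD}
 2^k \le \log D \ll k 2^k,
\end{equation}
where the implied constant depends only on $\Pri$.

\begin{Theorem}
\label{thm:exc}
Let $E$ be admissible with $\# Z(E) \le 2^{10}$. Then the number of
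$d \in \DD$ that are silent for $E$ and satisfy
$R(E^d) < 2^{k-2} \la(E)$ is at most $\frac18 \, 4^{-k} \# \DD$.
\end{Theorem}

For the proof we need a version of Erd\H{o}s's theorem on boxes in dense
sets \cite{E}, with sides of unequal length.

\begin{Lemma}
\label{lem:erdos}
Let $0 < \delta \le 1$, and let $Y_1, \ldots, Y_k$ be finite sets with
$\# Y_i \ge (2/\delta)^{2^{i-1}}$. Then every subset
$\Sigma \subset Y_1 \times \ldots \times Y_k$ of density at least $\delta$
contains a product of $k$ sets of size $2$.
\end{Lemma}

\begin{Proof}
We use induction on $k$, the case $k=1$ being clear. For
$z \in Y_2 \times \ldots \times Y_k$ let $\nu(z)$ be the number of
$y \in Y_1$ with $(y,z) \in \Sigma$. The mean of $\nu$ is at least
$\delta \, \#Y_1 \ge 2$. By convexity the mean of $\nu(\nu-1)$ is at least
$\frac12 (\delta \, \#Y_1)^2$. So there exist $y \not= y'$ such that the
set of $z$ with $(y,z), (y',z) \in \Sigma$ has density at least
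$\delta' = \delta^2/2$. Since $2/\delta' = (2/\delta)^2$, the induction
hypothesis applies to this set.
\end{Proof}

\begin{ProofOf}{Theorem~\ref{thm:exc}}
We take $t = 10$ in Section~\ref{sec:box}, so that there are $2^{20k}$
colours. For each $d$ to be counted we choose $P \in E^d(\Q)$ of infinite
order with $\hh(P) < 2^{k-2}\la(E)$, and $S$ with $2^k S = P$. We give $d$
the colour of $(d,S)$. By Theorem~\ref{thm:box}(ii) no colour class
contains a box. By Lemma~\ref{lem:erdos} with $\delta = 2^{1-24k}$, each
class has fewer than $\delta \, \#\DD$ elements. So the total is less than
$2^{1-4k} \#\DD$, and $2^{1-4k} \le \frac18 \, 4^{-k}$ since $k \ge 2$.
\end{ProofOf}

\section{Curves of rank one}
\label{sec:rank}

In this section $\Pri$ is the set of all primes $p \equiv 1 \pmod 8$. A
family of elliptic curves defined by congruence conditions on $(A,B)$, and
possibly by the sign of the discriminant, is {\em large} if for all
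sufficiently large $p$ the condition at $p$ allows every pair with
$p^2 \nmid 4A^3+27B^2$. We use the following results.

\begin{Theorem}
\label{thm:quoted}
\begin{enumerate}
\item The density of a large family is the product of its local densities.
For $p = 2$ and $p=5$ the average of $\# \Sel_p(E)$ over a large family is
$p+1$.
\item If $E(\Q)[p]=0$ then $\dim \Sel_p(E)$ is odd if and only if $E$ has
root number $-1$.
\item Let $E$ have conductor $N$ and good ordinary reduction at $5$.
Suppose that $E[5]$ is irreducible, that at least two primes divide $N$
exactly, and that $E[5]$ is ramified at all such primes. If
$\# \Sel_5(E) = 5$ then $E$ has rank one.
\item Outside a set of curves of density zero, $E[2]$ and $E[5]$ are
irreducible and at least two primes divide the conductor exactly.
\end{enumerate}
\end{Theorem}

\begin{Proof}
Part (i) is proved in \cite[Section 3]{BS2} and \cite[Section 4]{BS5}, and
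part (ii) in \cite{DD}; see also \cite[Theorems 13 and 15]{BSZ}. Part (iii)
is the theorem of W.~Zhang \cite{Z}, in the form given in
\cite[Theorem 9]{BSZ}. Part (iv) is \cite[Lemma 20]{BSZ}.
\end{Proof}

Let $\FF$ be the family of curves $y^2 + y = x^3 + ax + b$, with
$a,b \in \Z$, for which
\[ \Delta = -64a^3 - 27(4b+1)^2 \]
is positive and squarefree, and $5 \nmid a \Delta$. Here
$(A,B) = (16a, 64b+16)$ and $4A^3+27B^2 = -256\Delta$. So $\FF$ is a large
family, and $\FF(X) = \{ E \in \FF : H(E) \le X \}$ has $\gg X^{5/6}$
elements. Each $E \in \FF$ has conductor $\Delta_E = \Delta$ and good
ordinary reduction at $5$. The curves $E$ and $E^{-1}$ are both admissible.
They have the same silent primes, and $\la(E^{-1}) = \la(E)$. We note that
$E^{-1} \notin \FF$, since $-B \not\equiv 16 \pmod{64}$.

\begin{Lemma}
\label{lem:fam}
\begin{enumerate}
\item All but $o(X^{5/6})$ of the curves $E \in \FF(X)$ satisfy
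$\la(E) \ge \frac1{20} \log X$.
\item Let $E \in \FF$, and let $d \equiv 1 \pmod 8$ be silent, possibly
$d=1$. Then $E^d$ and $E^{-d}$ have height $d^6 H(E)$ and opposite root
numbers.
\end{enumerate}
\end{Lemma}

\begin{Proof}
(i) For each of the $O(X^{1/3})$ values of $a$ there are $O(X^{3/8})$
values of $b$ with $|\Delta| < X^{3/4}$. So we may assume
$\Delta \ge X^{3/4}$. Since $\max(1,|j(E)|) \ll X/\Delta$ we then have
\[ \la(E) \ge \tfrac18 \log \Delta - \tfrac1{24} \log X - O(1)
   \ge \tfrac5{96} \log X - O(1). \]
(ii) Silent primes do not divide $B$. So the equations with coefficients
$(Ad^2,\pm Bd^3)$ are the ones used to define the height. Twisting by a
quadratic Dirichlet character $\psi$ of conductor coprime to $\Delta$
multiplies the root number by $\psi(-\Delta)$. The characters attached to
$d$ and $-d$ differ by the character of conductor $4$, and
$-\Delta \equiv 3 \pmod 4$.
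\end{Proof}

This way of producing odd Selmer groups, by pairing a curve with its twist
by $-1$, is taken from \cite{BS5}.

\medskip

\begin{ProofOf}{Theorem~\ref{thm:main}}
Let $k$ be least with $2^k \ge 160 \, T$. This fixes the finite set $\DD$,
and we take $X$ large in terms of $k$.

For $d \in \DD$ let $\FF_d$ be the large family of curves in $\FF$ for
which $d$ is silent. For $p>3$ there are $(p^2-1)/3 \ge p^2/4$ irreducible
polynomials $x^3+Ax+B$ over $\F_p$. So $\FF_d$ has density at least
$4^{-k}$ in $\FF$. For $E \in \FF_d$ we write $E^{*d}$ for whichever of
$E^d$ and $E^{-d}$ has root number $-1$. We ignore the curves excluded by
Theorem~\ref{thm:quoted}(iv).

The twists of $\FF_d$ by $d$ and by $-d$ are again large families. So the
average over $\FF_d$ of
\[ \# \Sel_5(E^d) + \# \Sel_5(E^{-d}) \]
is $12$. By Theorem~\ref{thm:quoted}(ii) this sum is at least $6$, and it
is at least $126$ unless $\# \Sel_5(E^{*d}) = 5$. Therefore
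$\# \Sel_5(E^{*d}) = 5$ outside a subset of $\FF_d$ of upper density
$1/20$. The primes dividing the conductor of $E^{*d}$ exactly are those
dividing $\Delta$. At each of them the minimal discriminant has valuation
$1$, and so the $5$-torsion is ramified. Hence
Theorem~\ref{thm:quoted}(iii) shows that these curves $E^{*d}$ have rank
one. Since the average of $\# \Sel_2(E)$ over $\FF_d$ is $3$, we also have
$\# \Sel_2(E) \le 16$ outside a subset of upper density $3/32$.

Combining these facts with Lemmas~\ref{lem:sel}(i) and~\ref{lem:fam}(i), we
find at least
\[ \tfrac34 \, 4^{-k} \, \# \FF(X) \, \# \DD \]
pairs $(E,d) \in \FF(X) \times \DD$ such that $d$ is silent, $E^{*d}$ has
rank one, $\# Z(E) \le 2^{10}$ and $\la(E) \ge \frac1{20}\log X$. For each
$E$ that occurs we apply Theorem~\ref{thm:exc} to $E$ and to $E^{-1}$. This
removes at most $\frac14 \, 4^{-k} \# \DD$ values of $d$, and the pairs
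that remain satisfy
\[ R(E^{*d}) \ge \tfrac{1}{80} \, 2^k \log X \ge 2T \log X. \]
Some $d \in \DD$ occurs in at least $\frac12 \, 4^{-k} \# \FF(X)$ of these
pairs. For this $d$ the curves $E^{*d}$ are distinct, and their height is
at most $D^6 X \le X^2$. So they satisfy the inequality in the theorem.
This holds for all large $X$, and so the lower density is
$\gg 4^{-k} D^{-5}$. By~(\ref{sizeD}) this is at least
$\exp(-C \, T \log T)$.
\end{ProofOf}

When $k$ grows with $X$ we can no longer average over each family $\FF_d$.
Instead we use that silent twists preserve the $2$-Selmer group.

\medskip

\begin{ProofOf}{Theorem~\ref{thm:unif}}
Let $k$ be least with $2^k \ge 160 \, T$ and $k \ge k_0$, where $k_0$ is an
absolute constant chosen below. By~(\ref{sizeD}) we have $D \le X^{1/18}$
if $c$ is small enough. We put $X_0 = X/D^6$. Then $X_0 \ge X^{2/3}$ and
$D \le X_0^{1/12}$.

The average over $\FF$ of $\# \Sel_2(E) + \# \Sel_2(E^{-1})$ is $6$. If
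$E(\Q)[2]=0$ then by Lemma~\ref{lem:fam}(ii) one of these two groups has
odd dimension. So the sum is at least $3$, and it is at least $9$ unless
that group has order $2$. It therefore has order $2$ on a subset of $\FF$
of lower density at least $1/2$. With Lemma~\ref{lem:fam}(i) this gives a
set $\GG$ of $\gg X_0^{5/6}$ admissible curves of height at most $X_0$,
each satisfying
\[ E(\Q)[2]=0, \qquad \# \Sel_2(E) = 2, \qquad
   \la(E) \ge \tfrac1{20} \log X_0. \]

Now choose $(A,B) \in \Z^2$ uniformly with $\max(4|A|^3,27B^2) \le X_0$.
Put $\rho_p = \frac13(1-p^{-2})$, so that $\rho_p > 0.33$ for
$p \in \Pri$. For distinct $p,p' \in Y_i$ the cubic $x^3+Ax+B$ is
irreducible mod $p$ with probability $\rho_p + O(D X_0^{-1/3})$, and
irreducible mod both primes with probability
$\rho_p \rho_{p'} + O(D^2 X_0^{-1/3})$. Hence the proportion of
$p \in Y_i$ at which it is irreducible has variance
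\[ O\big(1/\#Y_i + D^2 X_0^{-1/3}\big) = O(1/\#Y_i). \]
By Chebyshev's inequality, the probability that this proportion is less
than $1/4$ for some $i$ is $O(2^{-24k})$. So if $k_0$ is large enough then
at least half the curves in $\GG$ have at least $4^{-k}\#\DD$ silent
integers in $\DD$. By Lemma~\ref{lem:sel}(i) and Theorem~\ref{thm:exc}, at
least half of these integers satisfy
\[ R(E^d) \ge \tfrac1{80} \, 2^k \log X_0 \ge T \log X. \]

For each such pair $(E,d)$ we have $\# \Sel_2(E^d) = 2$ by
Lemma~\ref{lem:sel}(ii). Since $E^d(\Q)[2]=0$ and the Cassels-Tate pairing
is alternating, the $2^\infty$-Selmer group of $E^d$ has corank one. By
\cite{O} the curve $E^d$ has rank one. Taking the value of $d$ that occurs
most often gives $\gg 4^{-k} D^{-5} X^{5/6}$ distinct curves of height at
most $X$. We conclude by~(\ref{sizeD}).
\end{ProofOf}

\section{Genus one models}
\label{sec:models}

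In this section we prove Theorem~\ref{thm:models}. Fix $n \in \{2,3,4,5\}$.
The space $V$ of models of degree $n$ has dimension $m = 5,10,20,50$. It
has invariants $c_4$ and $c_6$, and
$\Ht(\Phi) = \max(|c_4(\Phi)|^3,c_6(\Phi)^2)$ is homogeneous of degree
$e = 6m/5$. Let $G$ be the group acting on $V$, and preserving the
invariants, that is defined in \cite[Section 4]{B} for $n \le 4$ and in
\cite[Section 2]{BS5} for $n=5$. A non-singular model over $\Q$ defines an
$n$-covering of its Jacobian $E$. The covering map is
\[ \pi : \CC_\Phi \to E \, ; \qquad Q \mapsto [nQ - \Theta], \]
where $\Theta$ is the pull-back of a hyperplane in $\PP^{n-1}$. For $n$
prime we call the model {\em generic} if this covering is non-trivial. For
$n=4$ we require that the $2$-covering it lies above is non-trivial.

\begin{Theorem}
\label{thm:minred}
\begin{enumerate}
\item There is an integer $u \ge 1$ such that, for every elliptic curve
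$E : y^2 = x^3+Ax+B$ with $A,B \in \Z$ and every $P \in E(\Q)$, the pair
$(E,[(n-1).0_E + P])$ is represented by a model $\Phi \in V(\Z)$ with
$c_4(\Phi) = -48u^4A$ and $c_6(\Phi) = -864u^6B$.
\item A fundamental domain for $G(\Z)$ acting on the non-singular
$\Phi \in V(\R)$ with $\Ht(\Phi) \le 1$ has finite volume $\kappa$. The
number of $G(\Z)$-orbits of generic $\Phi \in V(\Z)$ with $\Ht(\Phi) \le X$
is $(\kappa + o(1)) X^{5/6}$.
\end{enumerate}
\end{Theorem}

\begin{Proof}
Part (i) follows from the minimisation theorems \cite[Theorem 1.1]{CFS} and
\cite[Theorem 2.1]{F}. Part (ii) is due to Bhargava and Shankar. See
\cite[Section 4]{B} for both parts when $n \le 4$, and
\cite[Sections 2 and 3]{BS5} when $n=5$. (In these references the two terms
in the height are scaled by constants. This makes no difference to the next
corollary.)
\end{Proof}

The following consequence is the argument of \cite[Section 4]{B}.

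\begin{Corollary}
\label{cor:red}
For each $\eps>0$ there exists $r$ such that, for $X$ sufficiently large,
all but $\eps X^{5/6}$ of the orbits in Theorem~\ref{thm:minred}(ii)
contain a model with $\|\Phi\| \le r X^{1/e}$.
\end{Corollary}

\begin{Proof}
Let $\Omega$ be a bounded Jordan measurable subset of a fundamental domain
as in Theorem~\ref{thm:minred}(ii), of volume greater than
$\kappa - \eps/2$. The region $X^{1/e} \Omega$ contains at least
$(\kappa - \eps/2) X^{5/6}$ integral points, and these are pairwise
inequivalent. By Hilbert's irreducibility theorem only $o(X^{5/6})$ of them
fail to be generic. We take $r = \sup_{\Phi \in \Omega} \|\Phi\|$.
\end{Proof}

\begin{Lemma}
\label{lem:cover}
There is a constant $C_n \ge 1$ such that for all non-singular
$\Phi \in V(\Z)$ and all $Q \in \CC_\Phi(\Q)$ we have
\[ \hh(\pi(Q)) \le C_n (\log H(Q) + \log \|\Phi\| + 1). \]
\end{Lemma}

\begin{Proof}
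Let $U \subset V$ be the variety of non-singular models and $\CC \to U$ the
universal curve. Its relative Jacobian is an elliptic curve over $U$, and
the maps $\pi$ fit together to give a morphism from $\CC$ to this Jacobian.
We cover $U$ by finitely many affine open sets, defined over $\Q$, on which
the Jacobian has an equation $y^2 = x^3 + \alpha x + \beta$. Over each of
them $\alpha$, $\beta$ and $x \circ \pi$ are morphisms from a
quasi-projective variety to $\PP^1$. So the logarithmic heights of their
values at $(\Phi,Q)$ are $O(\log H(Q) + \log\|\Phi\| + 1)$. The duplication
formula gives $h(x(2P)) \le 4h(x(P)) + O(h(\alpha) + h(\beta) + 1)$, and
hence
\[ \hh(P) \le \tfrac12 h(x(P)) + O(h(\alpha) + h(\beta) + 1). \]
We apply this with $P = \pi(Q)$.
\end{Proof}

\begin{ProofOf}{Theorem~\ref{thm:models}}
We apply Theorem~\ref{thm:main} with $2C_n(T+3)$ in place of $T$. It gives
$\delta>0$ such that, for all large $X$, there are at least
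$\delta X^{5/6}$ curves $E$ of rank one for which the models in
Theorem~\ref{thm:minred}(i) have $\Ht(\Phi) \le X$, and
\begin{equation}
\label{big}
 R(E) \ge C_n (T+3) \log X.
\end{equation}
Here we have discarded the $o(X^{5/6})$ curves with $H(E) < X^{1/2}$.

For each such curve let $P$ generate $E(\Q)$ modulo torsion, and let $\Phi$
be the model given by Theorem~\ref{thm:minred}(i). It is soluble, since
$\CC_\Phi \cong E$. It is generic, since $P$ is not divisible in $E(\Q)$ by
any prime. Different curves give models with different invariants. By
Corollary~\ref{cor:red} with $\eps = \delta/2$ we may arrange that at least
$\frac12 \delta X^{5/6}$ of these models satisfy
$\|\Phi\| \le r X^{1/e} \le X$.

Under the isomorphism $\CC_\Phi \cong E$ the covering map is
$Q \mapsto nQ - P$. So $\pi(Q)$ has infinite order for every
$Q \in \CC_\Phi(\Q)$. By~(\ref{big}) and Lemma~\ref{lem:cover} it follows
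that $H(Q) > X^T \ge \|\Phi\|^T$. The total number of integral models with
$\|\Phi\| \le rX^{1/e}$ is $O(r^m X^{5/6})$, and $r$ does not depend on
$X$. So the models we have found make up a proportion bounded away from
zero.
\end{ProofOf}

\section{An example}
\label{sec:ex}

Let $E_0$ be the curve $y^2 + y = x^3 - x$ of conductor $37$. It is
admissible, and it has rank one and $\# \Sel_2(E_0) = 2$. Let $\Pri$ be the
set of primes $p \equiv 1 \pmod{8 \cdot 7 \cdot 37}$ that are silent for
$E_0$. The field $\Q(E_0[2])$ has Galois group $S_3$ and quadratic subfield
$\Q(\sqrt{37})$. So $\Pri$ has positive density by Chebotarev's theorem.

Kriz and Li \cite[Theorem 4.3 and Section 6]{KL} prove, using Heegner
points, that $E_0^s$ has rank one whenever $s \equiv 1 \pmod 4$ is a
positive product of distinct primes that split in $\Q(\sqrt{-7})$ and have
Frobenius of order $3$ on $E_0[2]$. This includes all squarefree products
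of primes in $\Pri$.

\begin{Proposition}
There are infinitely many squarefree $s>0$ such that $E_0^s$ has rank one
and
\[ R(E_0^s) \gg \frac{(\log s)^2}{\log\log s}. \]
\end{Proposition}

\begin{Proof}
Let $k$ be large, and define $\DD$ using the present set $\Pri$. Choose
$p \in \Pri$ with $D < p < 2D$, and put $E = E_0^p$. Then $E$ is admissible
and every $d \in \DD$ is silent for $E$. Moreover
$\# Z(E) = \# Z(E_0) \le 2^7$ and $\la(E) = \frac12 \log p + O(1)$. By
Theorem~\ref{thm:exc} there exists $d \in \DD$ with
$R(E^d) \gg 2^k \log p$. We take $s = pd$, so that $E^d = E_0^s$ has rank
one and $p < s < p^2$. By~(\ref{sizeD}) we have
$2^k \le \log s \ll k2^k$. Therefore $2^k \gg \log s/\log\log s$, and the
proposition follows.
\end{Proof}

\end{document}
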